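\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\Res}{Res}

\title{Sumsets of Higher Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Erd\H{o}s conjectured that a convex set of $n$ real numbers determines at least $cn^{2-\eps}$ sums. We prove this estimate for all sets that are convex to a high enough order, the order depending only on $\eps$. More generally, if the $k$-th differences of $A$ are all positive or all negative, and $k$ is large, then $|A+B|\geq c(|A||B|)^{1-\eps}$ for every finite set $B$, and the $h$-fold additive energy of $A$ is $O(|A|^{h+\eps})$. Examples show that $k$ has to grow with $h$ and $1/\eps$, and that it is not enough for the higher differences to be distinct.
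\end{abstract}

\section{Introduction}

For finite sets $A,B\subset\R$ we write $A+B=\{a+b: a\in A,\ b\in B\}$, and $hA$ for the sum of $h$ copies of $A$. We put $[n]=\{1,\ldots,n\}$ and $\Delta a_i=a_{i+1}-a_i$. A set $A=\{a_1<\ldots<a_n\}$ is {\em convex} if $\Delta^2a_i>0$ for all $i$. A conjecture of Erd\H{o}s, recorded by Hegyv\'ari \cite{He}, says that a convex set satisfies
\[
|A\pm A|\geq c_\eps n^{2-\eps}\qquad\text{for every }\eps>0.
\]
Elekes, Nathanson, and Ruzsa \cite{ENR} obtained the exponent $3/2$. For that exponent a much weaker hypothesis suffices.

\begin{theorem}[\cite{RSSS}]\label{old}
If the differences $\Delta a_i$ are all distinct, then $|A+B|\geq c|A||B|^{1/2}$ for every finite $B\subset\R$, where $c>0$ is absolute.
\end{theorem}

Ruzsa and Solymosi \cite{RS} showed that this hypothesis cannot give the conjecture, by constructing such sets with $|A+A|\leq|A|^{1.9}$. For convex sets they asked the first three questions below, and noted that no example with $|A+B|\leq(|A||B|)^{1-c}$ was known to them. The fourth question is the subject of \cite{HRR} and \cite{BHR}. There a set is called {\em $r$-convex} if each of the sequences $\Delta a,\ldots,\Delta^ra$ is strictly monotone.

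\begin{enumerate}
\item How small can $A+B$ be if $A$ is convex and $B$ is arbitrary?
\item How small can $A+A$ be if $A$ is convex?
\item How small can $A+B$ be if both sets are convex?
\item What improves if $A$ is $r$-convex with $r$ large? In particular, how small can $hA$ be?
\end{enumerate}

The earlier estimates known to us are the following.

\begin{enumerate}
\item Theorem \ref{old}.
\item Cushman, Demeter, and Wu \cite{CDW} proved $|A+A|\geq c_\eps n^{8/5-\eps}$ and $|A-A|\geq c_\eps n^{5/3-\eps}$.
\item For $|A|=|B|$ the exponent exceeds $3/2$; see \cite{RS} for Shkredov's value $30/19$.
\item Hanson, Roche-Newton, and Rudnev \cite{HRR} proved $|2^rA-(2^r-1)A|\geq c_rn^{r+1}$. Bradshaw, Hanson, and Rudnev \cite{BHR} proved energy bounds which give $|hA|\geq cn^{\log_2h-O(1)}$ when $r\geq\log_2h$. For two summands they gained only a little from higher convexity, and we know of no earlier exponent above $5/3$ for any $r$.
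\end{enumerate}

We show that in all of these questions the exponent tends to the largest conceivable value as the order of convexity grows. Only one of the sign conditions is needed. Call a finite sequence {\em $k$-signed} if its $k$-th differences are all positive or all negative, and call a set $k$-signed if its increasing enumeration is. Thus convex sets are $2$-signed, and an $r$-convex set is $k$-signed for every $k\leq r+1$. Let $T_h(A)$ be the number of solutions of
\[
a_{i_1}+\ldots+a_{i_h}=a_{j_1}+\ldots+a_{j_h}.
\]
The trivial solutions give $T_h(A)\geq n^h$.

\begin{theorem}\label{main}
For every integer $h\geq1$ and every $\eps>0$ there is a $k_0$ with the following property. If $k\geq k_0$ and $A=(a_1,\ldots,a_n)$ is a $k$-signed sequence of real numbers, then
\[
T_h(A)\leq Cn^{h+\eps},
\]
where $C$ depends only on $h$, $\eps$, and $k$.
\end{theorem}

\begin{corollary}\label{sums}
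Let $h\geq 1$ and $\eps>0$, and let $k$ be large enough in terms of them. There is a $c=c(h,\eps,k)>0$ such that every $k$-signed set $A$ and every finite set $B\subset\R$ satisfy
\[
|hA|\geq c|A|^{h-\eps}\qquad\text{and}\qquad|A+B|\geq c\,(|A||B|)^{1-\eps}.
\]
In particular $|A\pm A|\geq c|A|^{2-2\eps}$.
\end{corollary}

We have not computed $k_0$, and the conjecture for ordinary convex sets remains open. The corollary does restrict the possible counterexamples. Apply it to the longest $k$-signed block of a set with $|A+A|\leq n^{2-\theta}$. It shows that, for each large $k$ and $n\geq n_0(k,\theta)$, the $k$-th differences of the set vanish or change sign at least $n^{\theta/2}$ times.

Bounds like Theorem \ref{main} were known for particular sequences. Examples are the high powers (Salberger and Wooley \cite{SW}) and the logarithms of polynomial values (Wang and Xu \cite{WX}); Harrison \cite{Har} treats irrational powers by o-minimal point counting. In our setting there is no formula for $a_i$, and the bound is uniform over all sequences with the sign condition.

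\section{Lower bounds using rational points}

Here is the plan. On suitable intervals a $k$-signed sequence is extremely close to a real polynomial $P$. By the determinant method, the solutions counted by $T_h$ lie on few algebraic varieties, whose degrees do not depend on $k$. If one of them has dimension greater than $h$, its tangent vectors give many approximate rational relations among the values of $P'$. Either such relations are rare, or they are exact relations among the values of an algebraic function that is not a polynomial. That function has a pole or a branch point. This forces certain integers attached to the $2h$ variables to share their prime factors, which happens for only about $n^h$ tuples.

Lemmas \ref{thin} and \ref{tangent} adapt the method of Bombieri and Pila \cite{BP} and of Pila and Wilkie \cite{PW}, which Habegger \cite{Hab} extended to points near a set. Covering the solutions of a diagonal equation by subvarieties of small degree is also the strategy of \cite{SW}. Counting through shared primes is familiar from Karatsuba's work on sums of reciprocals, and ramified primes are used to separate the values of an algebraic function by Dvornicich and Zannier \cite{DZ}.

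\subsection{Tools}

Let $\sigma_1=\ldots=\sigma_h=1$ and $\sigma_{h+1}=\ldots=\sigma_{2h}=-1$. For a real function $b$ on a finite set $X$ and for $\delta\geq0$, put
\[
N_h(X,\delta)=\#\Big\{\bx\in X^{2h}:\Big|\sum_i\sigma_ib(x_i)\Big|\leq\delta\Big\}.
\]

\begin{lemma}\label{holder}
{\rm(i)} If $X$ is partitioned into $X_1,\ldots,X_m$, then
\[
N_h(X,\delta)\leq2m^{2h}\max_jN_h(X_j,2\delta).
\]
{\rm(ii)} For $t\leq2h$, any signs, and any $y\in\R$, the inequality $|\sum_{i\leq t}\pm b(x_i)-y|\leq\delta$ has at most $2N_h(X,2\delta)^{t/2h}$ solutions in $X^t$.
\end{lemma}

\begin{proof}
Since $X$ is finite we may assume $\delta>0$. Let $\mu$ be the Fej\'er probability measure, with Fourier transform $\max(0,1-|u|/2\delta)$, and let $S_X(\theta)=\sum_{x\in X}e^{2\pi i\theta b(x)}$. Then
\[
\tfrac12N_h(X,\delta)\leq\int|S_X|^{2h}\,d\mu\leq N_h(X,2\delta),
\]
and the count in (ii) is at most $2\int|S_X|^t\,d\mu$. Now use the inequalities of Minkowski and H\"older.
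\end{proof}

The {\em height} of a rational point is the largest absolute value of a numerator or denominator of its coordinates, written in lowest terms. Varieties are affine and complex. The {\em complexity} of a semialgebraic set bounds the number and the degrees of the polynomials defining it, but not their coefficients. We quote two theorems.

\begin{theorem}[Yomdin and Gromov; see \cite{Bu,PW}]\label{YG}
A compact semialgebraic set $Z\subset[-1,1]^m$ of dimension less than $m$ and complexity at most $\kappa$ is covered by the images of $O_{m,r,\kappa}(1)$ maps $(0,1)^{m-1}\to[-1,1]^m$ of class $C^r$, whose partial derivatives of order at most $r$ are bounded by $1$.
\end{theorem}

\begin{theorem}[Walkowiak \cite{Wa}; see also \cite{PS}]\label{HIT}
Let $H\in\Z[t,z]$ be irreducible over $\Q$, of total degree at most $d$ and of positive degree in $z$, with coefficients bounded by $L$. For $Y\geq2$, the number of positive integers $t\leq Y$ for which $H(t,z)$ is reducible in $\Q[z]$ is $O_d\big(Y^{1/2}(\log 2LY)^{O(1)}\big)$.
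\end{theorem}

We also use B\'ezout's inequality and the following standard facts. An irreducible variety in $\C^s$ of dimension $m$ and degree $d$ has at most $dn^m$ points in $[n]^s$. Its ideal is generated in degrees bounded in terms of $s$ and $d$, and the degrees needed in the Nullstellensatz are bounded in terms of $s$ and the degrees of the data \cite{DS}. Finally, a factor of a nonzero integer polynomial of bounded degree has coefficients at most a constant times the largest coefficient of that polynomial (Gelfond's lemma, see \cite[Chapter 1]{BG}).

\subsection{Rational points where a polynomial is small}

In the next lemma it is essential that $d$ and $\lambda$ do not depend on $\kappa$.

\begin{lemma}\label{thin}
For $m\geq1$ and $\eta>0$ there are $d$ and $\lambda$ with the following property. Let $S\subset[-Y,Y]^m$ be a semialgebraic set of complexity at most $\kappa$ that contains no ball of radius $Y^{-\lambda}$, where $Y$ is large in terms of $m$ and $\eta$. Then the rational points of $S$ of height at most $Y$ lie on $O_{m,\eta,\kappa}(Y^\eta)$ hypersurfaces of degree at most $d$.
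\end{lemma}

\begin{proof}
Put $\lambda=(2m+3)d$, $r=\lceil m\lambda/\eta\rceil$, and $N=\binom{d+m}{m}$. The number of monomials of degree less than $r$ in $m-1$ variables is $O_{m,\eta}(d^{m-1})$. Choose $d$ so that this number is at most $N/2$.

Every point of $S$ is within $Y^{-\lambda}$ of the boundary $\partial S$, which has dimension less than $m$. Apply Theorem \ref{YG} to $Y^{-1}\partial S$, and cut the domain of each map $\phi$ into $O(Y^\eta)$ cubes of side at most $Y^{-\eta/m}$. Fix a map and a cube, and consider the rational points $\bx\in S$ of height at most $Y$ that are within $Y^{-\lambda}$ of $Y\phi(\bu)$ for some $\bu$ in the cube. By Taylor's theorem, for each monomial $\mu$ of degree at most $d$ there is a polynomial $\Pi_\mu$ of degree less than $r$ such that
\[
\mu(\bx)=\Pi_\mu(\bu)+O(Y^{d-\lambda}).
\]
So for any $N$ of these points the $N\times N$ matrix $(\mu(\bx_i))$ is the sum of a matrix of rank at most $N/2$ with entries $O(Y^d)$ and a matrix with entries $O(Y^{d-\lambda})$. Its determinant is therefore
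\[
O(Y^{dN-\lambda N/2})=O(Y^{-mdN-dN/2}).
\]
The determinant is also a rational number with denominator at most $Y^{mdN}$, so it is zero. Hence all of these points lie on one hypersurface of degree at most $d$.
\end{proof}

\begin{lemma}\label{descent}
Let $\Phi:\mathbb N\to\mathbb N$ be any function, and let $\cS$ be a set of rational points of height at most $Y$, where $Y\geq2$, on an irreducible variety $V_0\subset\C^s$. There is a $C=C(s,\deg V_0,\Phi)$ such that $\cS$ can be partitioned into at most $C$ parts $\cS_V\subset V$, where $V\subset V_0$ is irreducible of degree at most $C$, with the following properties.
\begin{enumerate}
\item[\rm(a)] Each $\bx\in\cS_V$ is a smooth point of $V$. If the coordinate $x_i$ is not constant on $V$, then some tangent vector $\bv$ at $\bx$ has $v_i\neq0$.
\item[\rm(b)] Every polynomial of degree at most $\Phi(\deg V)$ that vanishes on $\cS_V$ vanishes on $V$.
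\item[\rm(c)] The ideal of $V$ is generated by polynomials of degree at most $C$ with integer coefficients bounded by $Y^C$. The tangent space at each $\bx\in\cS_V$ has a basis of integer vectors of length at most $Y^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $\Phi$ so that the ideal of any irreducible $V$ is generated in degrees at most $\Phi(\deg V)$. We obtain (a) and (b) by induction on $\dim V_0$, dimension zero being trivial. The points of $V_0$ violating (a) lie on a hypersurface of bounded degree not containing $V_0$, given by a product of Jacobian minors. If the remaining points of $\cS$ satisfy (b), they form a part. If not, they lie on a second such hypersurface. In either case we apply the induction hypothesis to the components of the intersections of $V_0$ with these hypersurfaces.

By (b), the members of the ideal of $V$ of degree at most $\Phi(\deg V)$ are the solutions of a linear system whose coefficients are monomials evaluated on $\cS_V$. Cramer's rule gives the generators in (c). Applied to their Jacobian matrix, it gives the tangent vectors.
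\end{proof}

\begin{lemma}\label{tangent}
For $s\geq1$ and $\eta>0$ there is a $C=C(s,\eta)$ with the following property. Let $F\in\R[x_1,\ldots,x_s]$ have degree at most $k$, let $Y$ be large in terms of $s,\eta,k$, and let $0<\delta\leq Y^{-C}$. Let $\cS$ be a set of rational points of height at most $Y$ on which $|F|\leq\delta^2$. Then $\cS$ can be partitioned into at most $Y^\eta$ parts $\cS_V\subset V$, with $V$ irreducible of degree at most $C$, that satisfy {\rm(a)}, {\rm(c)}, and
\begin{enumerate}
\item[\rm(d)] $|\bv\cdot\nabla F(\bx)|\leq\delta|\bv|$ for every $\bx\in\cS_V$ and every real tangent vector $\bv$ of $V$ at $\bx$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{descent} with $V_0=\C^s$, and in each part keep the points that satisfy (d). We claim that the other points of a part $\cS_V$ lie on $O_{s,\eta,k}(Y^{\eta/2s})$ hypersurfaces that do not contain $V$ and have degree bounded in terms of $s$ and $\eta$. Given this, intersect $V$ with these hypersurfaces, apply Lemma \ref{descent} to the components, and repeat. The dimension drops in each round, and (d) is trivial in dimension zero. So we finish with $O_{s,\eta,k}(Y^{\eta/2})\leq Y^\eta$ parts.

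To prove the claim, let $m=\dim V\geq1$. Since $V$ is defined over $\Q$, its smooth real points form a manifold of dimension $m$. Take a projection $\pi$ onto $m$ of the coordinates, and let $x_j$ be one of these. Let $U$ be the set of smooth real points of $V$ in $[-Y,Y]^s$ at which $\pi$ is a local chart and
\[
|F|\leq\delta^2,\qquad|\partial F/\partial x_j|>\delta/m,
\]
the derivative being taken in this chart. Every point violating (d) belongs to one of these sets $U$.

The complexity of $U$ is bounded in terms of $s,\eta,k$. So the part of $U$ above a line parallel to the $x_j$ axis consists of $O_{s,\eta,k}(1)$ points and arcs, each arc being a graph over an interval. Along an arc $F$ is monotone, and the two inequalities show that the interval has length at most $2m\delta$. Hence $\pi(U)$ contains no ball of radius $\sqrt\delta$. If $C$ is large, Lemma \ref{thin} applies to $\pi(U)$ with $\eta/2s$ in place of $\eta$. The preimages of the resulting hypersurfaces do not contain $V$, because $\pi(V)$ contains an open subset of $\R^m$ when $U$ is nonempty.
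\end{proof}

\subsection{Tuples that share their primes}

Let $Q\in\Z[x]$ be nonconstant, primitive, and irreducible. Let $\ell$ be a prime and $\gamma$ a nonzero integer. For an integer $x$ with $Q(x)\neq0$ define
\begin{equation}\label{qdef}
q(x)=\prod\big\{p\text{ prime}: p\nmid\gamma,\ \ell\nmid v_p(Q(x))\big\}.
\end{equation}

\begin{lemma}\label{primes}
Let $\Theta\in\Z[x]$. Suppose that $\ell$, $\deg Q$, and $\deg\Theta$ are at most $C$, and that $\gamma$ and the coefficients of $Q$ and $\Theta$ are bounded by $n^C$. Let $X\subset[n]$ contain no root of $Q\Theta$, and let $|X_1|\leq n^{1/2+\eta}$, where $\eta>0$. Then at most $n^{s/2+s\eta+o(1)}$ tuples $\bx\in X^s$ satisfy
\begin{equation}\label{share}
q(x_i)\ \Big|\ \prod_{j\neq i}\Theta(x_j)\qquad\text{whenever }x_i\notin X_1.
\end{equation}
Here $o(1)\to0$ as $n\to\infty$ with $s$ and $C$ fixed.
\end{lemma}

\begin{proof}
By the divisor bound, $Q$ has $n^{o(1)}$ roots modulo any squarefree $g\leq n^{O(1)}$. So $g\mid q(x)$ for at most $n^{o(1)}(1+n/g)$ values $x\in X$.

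Next, for $q\leq2n$ at most $n^{o(1)}(n/q)^{1/2}$ values $x\in X$ have $q(x)=q$. Indeed, such an $x$ has the form $x_0+qt$, where $x_0\in(-q,0]$ is a root of $Q$ modulo $q$ and $1\leq t\leq n/q+1$. Also $Q(x)=ez^\ell$ with integers $e,z$, where $e$ is free of $\ell$-th powers and all its prime factors divide $\gamma q$. There are $n^{o(1)}$ choices of $x_0$ and $e$. For each choice, $ez^\ell-Q(x_0+qt)$ is irreducible in $\Q[t,z]$ by Eisenstein's criterion, and Theorem \ref{HIT} bounds the number of $t$.

Together these show that at most $n^{o(1)}\beta(r,g)$ values $x\in X$ satisfy $r\leq q(x)<2r$ and $g\mid q(x)$, where
\[
\beta(r,g)=\begin{cases}1+n/g&\text{if }r>n,\\ \sqrt{nr}/g&\text{if }r\leq n.\end{cases}
\]
Note that $\beta(r,g)\beta(r,g')\leq7n$ whenever $g,g'\geq1$ and $gg'\geq r/4$.

For a tuple satisfying (\ref{share}) and an index with $x_i\notin X_1$, round the three numbers
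\[
q(x_i),\qquad\gcd\Big(q(x_i),\prod_{j<i}\Theta(x_j)\Big),\qquad\gcd\Big(q(x_i),\prod_{j>i}\Theta(x_j)\Big)
\]
down to powers of two $r_i,g_i^-,g_i^+$. Then $g_i^-g_i^+\geq r_i/4$. Sort the tuples into $n^{o(1)}$ classes according to these numbers and to the set of $i$ with $x_i\in X_1$. In a fixed class put $\beta_i^\pm=n^{1/2+\eta}$ if $x_i\in X_1$, and $\beta_i^\pm=\beta(r_i,g_i^\pm)$ otherwise.

Once $x_1,\ldots,x_{i-1}$ are chosen, the first greatest common divisor has $n^{o(1)}$ possible values. So the class has at most $n^{o(1)}\prod_i\beta_i^-$ members. Choosing the variables in the opposite order gives the bound $n^{o(1)}\prod_i\beta_i^+$. The geometric mean of the two bounds is at most $n^{s/2+s\eta+o(1)}$.
\end{proof}

\subsection{Sequences with a single scale}

We will use Newton's formula in the following form. If $\Pi$ is the polynomial of degree at most $D$ that agrees with a sequence $b$ at $1,\ldots,D+1$, then
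\begin{equation}\label{newton}
b(x)-\Pi(x)=\sum_{y=D+2}^x\binom{x-y+D}{D}\,\Delta^{D+1}b(y-D-1),
\end{equation}
and the coefficients on the right add up to at most $x^{D+1}$.

\begin{proposition}\label{block}
For $h\geq1$ and $\eps>0$ there are positive integers $D$, $K$, and $k_0\geq D+2$ with the following property. If $k\geq k_0$, and $b:[n]\to\R$ is $k$-signed and satisfies $1\leq\Delta^{D+1}b\leq2$, then
\[
N_h([n],n^{-K})=O_{h,\eps,k}(n^{h+\eps}).
\]
\end{proposition}

\begin{proof}
Put $s=2h$ and $\eta=\min(\eps/4s,1/10)$. We choose $D$, then $K$, then $k_0$, each large in terms of what precedes it. We may assume that $n$ is large in terms of all of these and of $k$. Since the order of the choices matters, we fix the following language.
\begin{itemize}
\item The word {\em bounded}, and $O(\cdot)$ in an exponent, refer to constants depending only on $h$ and $\eta$. Elsewhere $O(\cdot)$ may depend on $h,\eta,D,K,k$.
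\item A quantity is {\em negligible} if its absolute value is at most $n^{-\omega}$, where $\omega$ depends only on $h,\eta,D,K$ and tends to infinity with $K$.
\item An algebraic number is {\em tame} if it has bounded degree and Weil height $n^{O(1)}$. Boundedly many field operations preserve tameness, and a nonzero tame number has absolute value between $n^{-O(1)}$ and $n^{O(1)}$ \cite[Chapter 1]{BG}.
\end{itemize}

\medskip
\noindent{\em Step 1. Passing to a polynomial.}
Let $\Pi$ be as in (\ref{newton}), with coefficient vector $\bp$, so that $|b-\Pi|\leq2n^{D+1}$. Put
\begin{equation}\label{mvec}
\bm(\bx)=\Big(\sum_i\sigma_ix_i^j\Big)_{0\leq j\leq D}\in\Z^{D+1}.
\end{equation}
Every $\bx$ counted by $N_h([n],n^{-K})$ has $\bp\cdot\bm(\bx)=O(n^{D+1})$. Keeping $b-\Pi$ fixed, replace $\bp$ by its orthogonal projection onto the span of these vectors $\bm(\bx)$. This loses no solution and changes neither $\Delta^{D+1}b$ nor $\Delta^kb$. Cramer's rule, applied to the Gram matrix of a basis chosen among the $\bm(\bx)$, bounds the new $\bp$. So we may assume
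\[
|b|\leq n^{E},\qquad E=E(h,D)\geq1.
\]

Set aside $\lfloor\sqrt n\rfloor$ integers at each end of $[n]$. For these two sets the trivial bound $N_h\leq n^h$ is enough. Cut the rest into $O(\log n)$ intervals, each having a length $L$ with $\sqrt n=O(L)$ and lying at distance at least $kL$ from both ends of $[n]$. Let $x$ be in such an interval. The $(k-1)$-th difference of $b$ at $y$ with step $L$, divided by $L^{k-1}$, is an average of values of $\Delta^{k-1}b$ on $[y,y+(k-1)L]$. Since $\Delta^{k-1}b$ is monotone, its value at $x$ lies between the averages for $y=x-(k-1)L$ and $y=x$. Therefore
\[
|\Delta^{k-1}b(x)|\leq2^kn^EL^{1-k}.
\]

Let $M=\lceil n^\eta\rceil$ and cut each interval into $M$ nearly equal intervals $J$. By (\ref{newton}), with $k-2$ in place of $D$, on each $J$ there is a real polynomial $P$ of degree less than $k$ such that
\begin{equation}\label{approx}
|b-P|=O(n^EM^{1-k})\leq n^{-K}.
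\end{equation}
Here we take $k_0>1+(E+K)/\eta$. Lagrange interpolation at $k$ well-spaced integers of $J$ shows that $P^{(j)}=O(n^E|J|^{-j})$ on the convex hull of $J$. Now cut each $J$ into $M$ nearly equal intervals $I$. Then $n^{1/4}\leq|I|\leq2n/M$, and on the convex hull of $I$
\begin{equation}\label{smooth}
P^{(j)}=O\big(n^E(M|I|)^{-j}\big)\qquad(j\geq0).
\end{equation}

Fix $I$, and let $\cS$ be the set counted by $N_h(I,4n^{-K})$. We will find a set $X_0$ of bounded size such that
\begin{equation}\label{goal}
|\cS\cap(I\setminus X_0)^s|\leq n^{h+(s+1)\eta+o(1)}.
\end{equation}
There are $O(n^{2\eta}\log n)$ intervals $I$. So two applications of Lemma \ref{holder}(i) then give $N_h([n],n^{-K})\leq n^{h+(3s+1)\eta+o(1)}$, which proves the proposition.

\medskip
\noindent{\em Step 2. Many solutions give a curve.}
By (\ref{approx}) we can apply Lemma \ref{tangent} to $\cS$, with $F=\sum_i\sigma_iP(x_i)$, $Y=n$, and $\delta=n^{-K/3}$. We get at most $n^\eta$ parts $\cS_V$, with $V$ of bounded degree. At each $\bx\in\cS_V$ the tangent space has a basis of integer vectors $\bv$ of length $n^{O(1)}$, and for these
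\begin{equation}\label{relation}
\sum_i\sigma_iv_iP'(x_i)\quad\text{is negligible.}
\end{equation}
The parts with $\dim V\leq h$ contain $O(n^{h+\eta})$ points in total.

If $\dim V>h$, put $\rho=s-\dim V<h$ and solve (\ref{relation}) by Cramer's rule. We find $\rho$ of the numbers $P'(x_i)$, forming a vector $\bc$, such that each of the other coordinates of $\bx$ belongs to
\[
X(\bc)=\big\{x\in I: |P'(x)-\bc\cdot\by|\leq\delta_1\text{ for some }\by\in\Q^\rho\text{ of height at most }n^{C_1}\big\}.
\]
Here $C_1\geq1$ is bounded and $\delta_1$ is negligible. Suppose that $|X(\bc)|\leq n^{1/s}$ for all these $\bc$. Choosing the $\rho$ distinguished coordinates first, we see that the parts with $\dim V>h$ contain $O(n^{h-1}\cdot n)$ points. Then (\ref{goal}) holds with $X_0$ empty.

So assume that $|X(\bc)|>n^{1/s}$ for some $\bc$. Choose one $\by$ for each $x\in X(\bc)$. Apply Lemma \ref{tangent} to the points $(x,\by)$ and the polynomial $P'(x)-\bc\cdot\by$, with $Y=n^{C_1}$, $\delta=\sqrt{\delta_1}$, and $1/(2sC_1)$ in place of $\eta$. One part has at least $n^{1/2s}$ points. Let $W\subset\C^{1+\rho}$ be its variety. The coordinate $x$ is not constant on $W$.

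If $\dim W\geq2$, then at a point of this part there is a nonzero integer tangent vector $(0,\bv)$ of length $n^{O(1)}$, and by (d) the number $\bc\cdot\bv$ is negligible. We use this relation to eliminate one entry of $\bc$. With a larger bounded $C_1$ and a larger negligible $\delta_1$, the set $X(\bc)$ loses no element, and we repeat the argument. As $\dim W\leq\rho+1$, this happens fewer than $h$ times.

We end with an irreducible curve $W$ of bounded degree, defined over $\Q$. It has at least $n^{1/2s}$ rational points $(x,\by)$ of height $n^{O(1)}$, with distinct $x\in I$, at which $P'(x)-\bc\cdot\by$ is negligible. Call these the {\em marked} points.

\medskip
\noindent{\em Step 3. The curve describes $P'$ on all of $I$.}
Let $\nu$ be the degree of $\Q(W)$ over $\Q(x)$, and let $z$ and $\bu=(u_1,\ldots,u_\rho)$ be new variables. Clearing denominators in the norm of $z-\bu\cdot\by$ gives an irreducible polynomial $G\in\Z[x,z,\bu]$ of bounded degree, with leading term $g(x)z^\nu$ in $z$. Up to a scalar it is the only polynomial of at most this degree such that $G(x,\bu\cdot\by,\bu)=0$ for all $\bu$ and all $(x,\by)\in W$. By B\'ezout's inequality it is enough to impose this linear condition at the marked points. Hence the coefficients of $G$ are $n^{O(1)}$.

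The bound for $\deg G$ depends only on $h$ and $\eta$. {\em We choose $D$ larger than this bound.}

Let $X_0$ be the set of roots of $g$. For $x\notin X_0$ there are points $(x,\by^{(j)})\in W$ with
\begin{equation}\label{norm}
G(x,z,\bu)=g(x)\prod_{j=1}^\nu\big(z-\bu\cdot\by^{(j)}\big).
\end{equation}
This holds for generic $x$ by definition, and for the other $x\notin X_0$ by continuity. Taking unit vectors for $\bu$ shows that the $\by^{(j)}$ have tame coordinates when $x\in I\setminus X_0$.

The polynomial $\Psi(x)=G(x,P'(x),\bc)$ is negligible at the marked values of $x$, since $G(x,\bc\cdot\by,\bc)=0$ there and $\bc=O(n^E)$. Say $|\Psi|\leq n^{-2t}$ at these values, where the integer $t$ tends to infinity with $K$. By (\ref{smooth}) and Leibniz's rule, $\Psi^{(t)}=O(n^{O(E)}(M|I|)^{-t})$ on the convex hull of $I$. The exponent $O(E)$ does not depend on $t$, because $\deg G$ is bounded. Interpolation at $t$ marked values, with the usual remainder term, gives
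\[
|\Psi(x)|\leq t\,n^{t}n^{-2t}+O\big(n^{O(E)}M^{-t}\big)\qquad(x\in I).
\]
So $\Psi$ is negligible on all of $I$. For $x\in I\setminus X_0$ we have $|g(x)|\geq1$, and by (\ref{norm}) we can choose a tame $\by_x$ such that
\begin{equation}\label{everywhere}
(x,\by_x)\in W\qquad\text{and}\qquad P'(x)-\bc\cdot\by_x\ \text{ is negligible.}
\end{equation}
From now on we discard the points of $\cS$ that have a coordinate in $X_0$.

\medskip
\noindent{\em Step 4. Exact relations.}
For every $\bx$ and $\bv$ as in (\ref{relation}), form the tame vector $\xi=\sum_i\sigma_iv_i\by_{x_i}$. By (\ref{relation}) and (\ref{everywhere}), $\bc\cdot\xi$ is negligible. Let
\[
U=\{\bu\in\C^\rho:\bu\cdot\xi=0\text{ for all these }\xi\}.
\]
At most $\rho$ of the equations define $U$. By Cramer's rule, $U$ has a basis of tame vectors, and it contains a vector $\bc'$ with $\bc-\bc'$ negligible.

We claim that for some basis vector $\bu$ the function $R=\bu\cdot\by$ on $W$ is not a polynomial in $x$. Otherwise $\bc'\cdot\by=\Lambda(x)$ on $W$ for some $\Lambda\in\C[x]$, and the identity $G(x,\Lambda(x),\bc')=0$ gives $\deg\Lambda\leq\deg G<D$. By (\ref{everywhere}), the polynomial $P'-\Lambda$ is negligible on $I\setminus X_0$. Its degree is less than $k$, so by interpolation at $k$ well-spaced points it is negligible on the convex hull of $I$. Then, at the first point $x$ of $I$,
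\[
\Delta^{D+1}P(x)=\int_0^1\Delta^D(P'-\Lambda)(x+\theta)\,d\theta
\]
is negligible. This contradicts (\ref{approx}) and $\Delta^{D+1}b\geq1$.

Fix such a $\bu$ and put $z_x=\bu\cdot\by_x$. By the definition of $U$ and by linearity,
\begin{equation}\label{exact}
\sum_i\sigma_iv_iz_{x_i}=0
\end{equation}
for every $\bx\in\cS_V$ and every tangent vector $\bv$ of $V$ at $\bx$. Refine each part by Lemma \ref{descent}, with a function $\Phi$ specified in Step 5. Tangent spaces only shrink, so (\ref{exact}) persists. We now have $O(n^\eta)$ parts satisfying (a), (b), (c), and (\ref{exact}). To prove (\ref{goal}) it remains to show that Lemma \ref{primes} applies to each nonempty part $\cS_V$. There are two cases.

\medskip
\noindent{\em Step 5. The case when $R$ is a rational function of $x$.}
Since $G(x,R(x),\bu)=0$, the function $gR$ is a polynomial of bounded degree, and $z_x=R(x)$ for $x\in I\setminus X_0$. As $R$ is not a polynomial, it has a pole $\alpha\in\C$, which is a root of $g$. Let $Q\in\Z[x]$ be the primitive minimal polynomial of $\alpha$. It divides $g$, so its coefficients are $n^{O(1)}$.

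Let $V^\circ$ be the set of smooth points of $V$ at which $\prod_jg(x_j)\neq0$. It contains $\cS_V$. At a point of $V^\circ$, the form
\[
\Omega=\sum_i\sigma_iR(x_i)\,dx_i
\]
vanishes on the tangent space exactly when the vector $(\sigma_iR(x_i)\prod_jg(x_j))_i$ lies in the span of the gradients of the generators of the ideal of $V$. This is the vanishing of certain minors, whose degrees are bounded in terms of $s$, $\deg V$, and $\deg G$. We take $\Phi(\deg V)$ to be such a bound. By (\ref{exact}) and (b), the form $\Omega$ vanishes on all of $V^\circ$.

Suppose that some point of $V$ has $x_i=\alpha$ and $g(x_j)\neq0$ for all $j\neq i$. Since $V$ is irreducible, there is a holomorphic arc $\phi$ in $V$ with $\phi(0)$ equal to this point and $\phi(\tau)\in V^\circ$ for small $\tau\neq0$. In the identity
\[
\sum_j\sigma_jR(\phi_j(\tau))\,\phi_j'(\tau)=0
\]
the $i$-th term has a pole at $\tau=0$ and the other terms do not. So there is no such point. As $V$ is defined over $\Q$, the same holds for the conjugates of $\alpha$. Thus $\prod_{j\neq i}g(x_j)$ vanishes on $V\cap\{Q(x_i)=0\}$.

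Let $f_1,f_2,\ldots$ be the generators from (c). The Nullstellensatz with bounded degrees, followed by Cramer's rule, gives an identity
\[
\gamma_i\prod_{j\neq i}g(x_j)^e=A_0\,Q(x_i)+\sum_{l\geq1}A_lf_l
\]
in $\Z[x_1,\ldots,x_s]$, with $e\geq1$ and an integer $0<\gamma_i\leq n^{O(1)}$. Put $\gamma=\prod_i\gamma_i$. For $\bx\in\cS_V$, every prime that divides $Q(x_i)$ but not $\gamma$ divides some $g(x_j)$ with $j\neq i$. So (\ref{share}) holds with $\Theta=g$, $\ell=2$, and $X_1$ empty.

\medskip
\noindent{\em Step 6. The case when $R$ is not a rational function of $x$.}
Let $H\in\Z[x,z]$ be the primitive polynomial, irreducible over $\Q$, with $H(x,R)=0$ on $W$. It divides the product of the conjugates of $G(x,z,\bu)$, so it has bounded degree and coefficients $n^{O(1)}$. Note that $H(x,z_x)=0$. Let $\Theta=\Res_z(H,\partial H/\partial z)$, a nonzero polynomial in $x$. Add its roots to $X_0$, and discard the corresponding points of $\cS$. For $x\in I\setminus X_0$ let $\cL_x$ be the splitting field of $H(x,z)$ over $\Q$. Every prime that ramifies in $\cL_x$ divides $\Theta(x)$.

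Since $\C$ is simply connected and $R$ is not rational, $R$ has a branch point $\alpha\in\C$. It is a root of $\Theta$. Let $Q$ be its primitive minimal polynomial, which divides $\Theta$. Take a ramified Puiseux expansion of $R$ at $\alpha$, and subtract its continuation once around $\alpha$. The terms with integer exponents cancel. So two roots of $H$ differ by a series whose order $\mu$ at $\alpha$ is not an integer. Let $\ell$ be a prime factor of the denominator of $\mu$; then $\ell\leq\deg H$.

The differences of the roots of $H$ are the roots in $w$ of
\[
H^*(x,w)=\Res_z\big(H(x,z),H(x,z+w)\big)=\sum_jQ(x)^{m_j}g_j(x)\,w^j.
\]
Here the sum runs over the nonzero coefficients, and $g_j\in\Z[x]$ is coprime to $Q$. The Newton polygon of the points $(j,m_j)$ therefore has a side of slope $-\mu$. Put $\gamma=\prod_j\Res(Q,g_j)$, a nonzero integer of size $n^{O(1)}$, and define $q(x)$ by (\ref{qdef}).

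Let $x\in I\setminus X_0$ and $p\mid q(x)$. Then $p$ divides $Q(x)$ and none of the $g_j(x)$. So the $p$-adic Newton polygon of $H^*(x,w)$ is the above polygon stretched vertically by the factor $v_p(Q(x))$. Hence some element of $\cL_x$ has $p$-adic valuation $\mu\,v_p(Q(x))$. This is not an integer, because $\ell\nmid v_p(Q(x))$. We conclude that {\em every prime factor of $q(x)$ ramifies in $\cL_x$.}

Let $X_1$ consist of the $x\in[n]$ for which $H(x,z)$ is reducible, together with the values of the coordinates that are constant on $V$. By Theorem \ref{HIT}, $|X_1|\leq n^{1/2+\eta}$. Let $\bx\in\cS_V$ and $x_i\notin X_1$. By (a) and (c) there is an integer tangent vector at $\bx$ with $v_i\neq0$. By (\ref{exact}), the number $z_{x_i}$ lies in the compositum of the fields $\cL_{x_j}$ with $j\neq i$. This compositum is normal over $\Q$ and $H(x_i,z)$ is irreducible, so it contains $\cL_{x_i}$. Therefore every prime factor of $q(x_i)$ ramifies in some $\cL_{x_j}$ with $j\neq i$, and divides $\Theta(x_j)$. This is (\ref{share}).

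\medskip
In both cases Lemma \ref{primes} gives $|\cS_V|\leq n^{h+s\eta+o(1)}$. Summing over the $O(n^\eta)$ parts proves (\ref{goal}).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The differences of a $k$-signed sequence may range over very many scales. We show that different scales hardly interact.

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $h$. Take $D,K,k_0$ from Proposition \ref{block} for $h$ and $\eps/3$. If $h\geq2$, increase $k_0$ so that the theorem holds for $h-1$ and $\eps/3$. Implied constants may now depend on $h,\eps,k$, and $n$ is large. Write $a(x)=a_x$.

If a sequence is $(j+1)$-signed, where $j\geq1$, then its $j$-th differences are strictly monotone, so it can be cut into two $j$-signed pieces. By Lemma \ref{holder}(i) we may therefore assume that $a$ is also $(D+2)$-signed and $(D+1)$-signed. After reversing the sequence and changing its sign if necessary,
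\[
d(x)=\Delta^{D+1}a(x-D-1)\qquad(D+2\leq x\leq n)
\]
is positive and increasing. By (\ref{newton}) we can write $a=\Pi+b$, where $\deg\Pi\leq D$ and
\[
d(x)\leq b(x)\leq n^{D+1}d(x)\qquad(x\geq D+2).
\]
For $j\in\Z$ let $I_j$ be the interval on which $2^j\leq d(x)<2^{j+1}$. Proposition \ref{block} applies on $I_j$ both to $2^{-j}a$ and to $2^{-j}b$.

Let $\Gamma$ be the set of nonzero values of $|\sum_i\sigma_i\Pi(x_i)|$ for $\bx\in[n]^{2h}$. Any $D+2$ of the vectors (\ref{mvec}) satisfy a nontrivial integer relation with coefficients $n^{O(1)}$. So, for a suitable constant $C$, the set $\Gamma$ has no $D+2$ elements each more than $n^C$ times the previous one. It follows that $\log_2\Gamma$ is covered by $D+1$ intervals of length $O(\log n)$. Call $j$ {\em special} if $\Gamma$ meets $[n^{-K-2}2^j,n^{D+2}2^j]$. There are $O(\log n)$ special indices.

Put $m=\lceil(K+D+4)\log_2n\rceil$. Partition $[n]$ into the set $[D+1]$, the intervals $I_j$ with $j$ special, and $m$ further sets, each the union of the $I_j$ with $j$ not special in one residue class modulo $m$. The first two kinds of sets have $N_h(\cdot,0)=O(n^{h+\eps/3})$. By Lemma \ref{holder}(i) it is enough to show that a set $X$ of the third kind carries $O(n^{h+2\eps/3})$ solutions of $\sum_i\sigma_ia(x_i)=0$.

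Take such a solution. Let $j$ be the largest index for which $I_j$ contains one of the $x_i$, and suppose that it contains $t$ of them. We have
\[
\Big|\sum_i\sigma_i\Pi(x_i)\Big|=\Big|\sum_i\sigma_ib(x_i)\Big|\leq n^{D+2}2^j.
\]
Since $j$ is not special, this number is less than $n^{-K-2}2^j$. The variables outside $I_j$ have $b(x_i)\leq n^{D+1}2^{j-m+1}\leq2n^{-K-3}2^j$. Hence
\begin{equation}\label{top}
\Big|\sum_{i:\,x_i\in I_j}\sigma_i2^{-j}b(x_i)\Big|\leq\tfrac12n^{-K}.
\end{equation}
As $2^{-j}b\geq1$ on $I_j$, we must have $t\geq2$.

Fix the positions of these $t$ variables. By Lemma \ref{holder}(ii) and Proposition \ref{block}, inequality (\ref{top}) has $O(|I_j|^{t/2}n^{\eps/3})$ solutions. Because $t\geq2$, the sum of this over $j$ is $O(n^{t/2+\eps/3})$. The other $2h-t\leq2(h-1)$ variables, if there are any, satisfy an equation $\sum\pm a(x_i)=y$ with $y$ now fixed. By Lemma \ref{holder}(ii) and the induction hypothesis, it has $O(n^{h-t/2+\eps/3})$ solutions. The product of the two counts is $O(n^{h+2\eps/3})$.
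\end{proof}

\begin{proof}[Proof of Corollary \ref{sums}]
The Cauchy--Schwarz inequality gives $|hA|\geq|A|^{2h}/T_h(A)$, and the first bound follows. For the second, take an integer $r\geq1/\eps$, and take $k$ so large that $|rA|\geq c|A|^{r-1}$. Pl\"unnecke's inequality \cite[Section 6.5]{TV} says that $|rA|\leq(|A+B|/|B|)^r|B|$. Therefore
\[
|A+B|\geq|rA|^{1/r}|B|^{1-1/r}\geq c^{1/r}(|A||B|)^{1-1/r}.\qedhere
\]
\end{proof}

\section{Constructions}

\subsection{The order and the exponent}

The order $k$ in Corollary \ref{sums} has to grow with both $h$ and $1/\eps$. The set $A=\{1^k,2^k,\ldots,n^k\}$ is $j$-signed for every $j\leq k$, and with $B=[n^k]$ we have
\[
|hA|\leq hn^k,\qquad|A+B|\leq2n^k=2(|A||B|)^{1-1/(k+1)}.
\]
So we need $k\geq h-\eps$ and $k\geq1/\eps-1$.

No order of convexity allows $\eps=0$. The set $A=\{\log1,\ldots,\log n\}$ is $k$-signed for every $k$, and $|A+A|$ is the number of distinct entries in the $n\times n$ multiplication table, which is $o(n^2)$ by a classical theorem of Erd\H{o}s.

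\subsection{Distinct higher differences}

In Theorem \ref{old} the differences need only be distinct, so one might hope that Corollary \ref{sums} needs only distinct higher differences. A variant of the Euler tour constructions in \cite{RSSS,RS} shows that this gives nothing beyond Theorem \ref{old}.

\begin{claim}
For every $k$ there are arbitrarily large sets $A$ and $B$, with $|A|=|B|=n$, such that for each $1\leq j\leq k$ the $j$-th differences of $A$ are all distinct, and
\[
|A+B|\leq2\sqrt{k+2}\;n^{3/2}.
\]
\end{claim}

\begin{proof}
Take $(k+2)m$ numbers in $(0,1)$ that are linearly independent over $\Q$. Split them into $k+2$ classes of size $m$, arranged in a cycle, and draw an edge from each number to every number of the next class. This digraph has an Euler tour, with $n=(k+2)m^2$ edges. Let $t_1,\ldots,t_n$ be its successive vertices, and put $a_i=i+t_i$ and $B=[n]$. Then $|A+B|\leq2n(k+2)m$, which is the stated bound.

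For $1\leq j\leq k$ the numbers $t_i,\ldots,t_{i+j}$ lie in different classes, and at least one class is missed. By linear independence, $\Delta^ja_i$ determines the set of these numbers, and their classes then determine their order. In particular $\Delta^ja_i$ determines the edge $(t_i,t_{i+1})$, and hence $i$.
\end{proof}

\end{document}
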